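\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\DD{\mathbb D}
\def\T{\mathcal T}
\def\Q{\mathcal Q}
\def\HH{\mathcal H^1}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\Xint#1{\mathchoice{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}{\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\avg{\Xint{-}}
\def\step#1#2{\par\medskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\par}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Approximation of bi-Sobolev homeomorphisms]{Smooth approximation of planar bi-Sobolev homeomorphisms}
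\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a planar $W^{1,p}$ homeomorphism with $W^{1,q}$ inverse, $1\le p,q<\infty$, is the $W^{1,p}$ limit of smooth, or piecewise affine, homeomorphisms whose inverses converge in $W^{1,q}$. If the map is $L$ bi-Lipschitz, the approximations are $CL$ bi-Lipschitz.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the simultaneous approximation of a homeomorphism $u:\Omega\to\Delta$ between bounded open subsets of $\R^2$ and of its inverse. Daneri and Pratelli~\cite{DP} obtained such an approximation, in the Sobolev norms, when $u$ is bi-Lipschitz. We remove this assumption: it is enough that the norms in question are finite. Here is the main result.

\begin{theorem}\label{main}
Let $\Omega,\Delta\subseteq\R^2$ be bounded open sets, let $1\le p,q<\infty$, and let $u:\Omega\to\Delta$ be a homeomorphism with $u\in W^{1,p}(\Omega)$ and $u^{-1}\in W^{1,q}(\Delta)$. For every $\bar\eps>0$ there is a smooth diffeomorphism $v$ of $\Omega$ onto $\Delta$ such that
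\[
\|u-v\|_{L^\infty(\Omega)}+\|u^{-1}-v^{-1}\|_{L^\infty(\Delta)}+\|Du-Dv\|_{L^p(\Omega)}+\|Du^{-1}-Dv^{-1}\|_{L^q(\Delta)}\le\bar\eps\,,
\]
and such that $v-u$ and $v^{-1}-u^{-1}$ tend to $0$ at $\partial\Omega$ and at $\partial\Delta$ respectively. If $u$ is $L$-Lipschitz then $v$ is $CL$-Lipschitz, and if $u^{-1}$ is $L'$-Lipschitz then $v^{-1}$ is $CL'$-Lipschitz, where $C$ is an absolute constant. There is also a countably piecewise affine homeomorphism $v$ with the same properties.
\end{theorem}

``Countably piecewise affine'' means affine on each triangle of a locally finite triangulation of $\Omega$. For $p=q$, Theorem~\ref{main} gives a positive answer, for planar maps between bounded sets, to a question of Iwaniec, Kovalev and Onninen~\cite[Question~4.2]{IKO}, see also~\cite[Question~2]{P}.

The approximating maps do not depend on the exponents, because the estimates behind Theorem~\ref{main} are pointwise. Given an open set $U$ and $h\in L^1(U)$, put $d_U(x)=\min\{1,d(x,\partial U)\}$ and, for $0<\eps\le1$,
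\[
M_\eps h(x)=\sup\bigg\{\avg_{B(x,t)}|h|:\ 0<t\le\eps\, d_U(x)\bigg\}\,.
\]

\begin{theorem}\label{pointwise}
Let $u:\Omega\to\Delta$ be a homeomorphism between bounded open subsets of $\R^2$, with $u\in W^{1,1}(\Omega)$ and $u^{-1}\in W^{1,1}(\Delta)$. There is a sequence of smooth diffeomorphisms, and also one of countably piecewise affine homeomorphisms, $v_k:\Omega\to\Delta$ such that
\begin{enumerate}
\item[(i)] $|v_k-u|\le \frac1k\, d_\Delta\circ u$ and $|v_k^{-1}-u^{-1}|\le\frac1k\, d_\Omega\circ u^{-1}$;
\item[(ii)] $|Dv_k|\le C M_{1/k}Du$ and $|Dv_k^{-1}|\le CM_{1/k}Du^{-1}$ a.e., with $C$ an absolute constant;
\item[(iii)] $Dv_k\to Du$ and $Dv_k^{-1}\to Du^{-1}$, a.e. and in $L^1$.
\end{enumerate}
\end{theorem}

The approximation of Sobolev homeomorphisms is known as the Ball--Evans problem, and it comes from nonlinear elasticity (see~\cite{Ball} and the survey~\cite{H}). If nothing is required of the inverses, the planar problem was solved by Iwaniec, Kovalev and Onninen~\cite{IKO} for $p>1$ and by Hencl and Pratelli~\cite{HP} for $p=1$. A solution in dimension three, again without Sobolev convergence of the inverses, is given in the recent preprints~\cite{OAI}.

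Less was known about the simultaneous approximation. Mora-Corral~\cite{MC} considered maps which are smooth outside a finite set, and Mora-Corral and Pratelli~\cite{MP} showed how to pass from piecewise affine maps to diffeomorphisms. The theorem of Daneri and Pratelli~\cite{DP} approximates an $L$ bi-Lipschitz map with piecewise affine maps of constant $CL^4$, and with diffeomorphisms of constant $CL^{28/3}$. Theorem~\ref{main} lowers both exponents to $1$, which is clearly the least possible. The case $p=q=1$ of the approximation is due to Pratelli~\cite{P}. His proof rests on the identity $\int_\Omega|Du|=\int_\Delta|Du^{-1}|$, which reduces the estimate of the inverse to that of the map and has no analogue for larger exponents. To our knowledge, the problem was open for every $p=q>1$.

Two extension results are also close to our subject. Koski and Onninen~\cite{KO} characterized the homeomorphisms of the circle which have a bi-Sobolev extension to the disc. Kovalev~\cite{K2} proved that a bi-Lipschitz embedding of the circle extends to the disc with linear bounds on the constants, improving~\cite{DP2,T}. His method is one of our main tools.

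Elastic energies blow up as the Jacobian tends to $0$, so they are not continuous under $W^{1,p}$ convergence alone. The control of the inverses gives the following.

\begin{corollary}\label{energy}
Let $u$ be as in Theorem~\ref{main}, with $\det Du>0$ a.e., and let $W$ be a continuous function on $\{\det A>0\}$ with
$0\le W(A)\le K\big(1+|A|^p+|A^{-1}|^q\det A\big)$ for some $K$. Then the maps of Theorem~\ref{pointwise} satisfy $\int_\Omega W(Dv_k)\to\int_\Omega W(Du)$.
\end{corollary}

For $p=q=2$ this includes the bi-conformal energy $W(A)=|A|^2+|A|^2/\det A$.

\section{Scheme of the proof and plan of the paper}

We write $f=u^{-1}$ throughout. As in~\cite{DP}, we first define the approximation on a grid and then fill the cells. The difficulty is that the image of a cell may be long, thin and winding, and that bounds for derivatives along the grid do not tell how close two different edges come in the image. For this reason we estimate the map and its inverse in two different ways.

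\smallskip\noindent\textbf{Two scales.} We divide $\Omega$ into cells of size $\delta(x)$. To each $y\in\Delta$ we associate the radius $r(y)$ at which $f$ oscillates, around $y$, by a small fixed fraction of $\delta$. This function is similar to the local feature size used in mesh generation~\cite{R}. Distant parts of the grid have images at distance at least $r$, and the ratio $\delta/r$ is bounded by the maximal function of $Df$. On the other hand, the images of suitable curves running along the grid have length bounded by $\delta$ times an average of $|Du|$.

\smallskip\noindent\textbf{Redrawing the grid.} We tile $\Delta$ with squares of size $r(y)$, and we redraw the image of the grid along their sides. Lengths grow at most by a constant factor, while all the details smaller than $r$ disappear. Each vertex is replaced by a tree, and the edges are cut when they reach these trees, as in the classical polygonal approximation of planar graphs (see~\cite{Moise}). Since our grid has only triple junctions, the result is again a copy of the grid. Where $u$ is almost affine we keep its interpolation; this is the idea of the ``Lebesgue squares'' of~\cite{DP}.

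\smallskip\noindent\textbf{Filling and smoothing.} The cells are filled by a variant of Kovalev's theorem in which the lower Lipschitz bound depends on the point. It is essential that the upper and the lower bound are each preserved up to a constant, independently of the other. The same extension result removes the singular points of the resulting map, and a mollification removes the singular lines.

\subsection*{Plan of the paper}
After the preliminaries of Section~\ref{s:prel}, we prove the extension result in Section~\ref{s:ext}. The grid is redrawn in Section~\ref{s:grid}, which is the core of the paper, and the cells are filled in Section~\ref{s:cells}. Section~\ref{s:smooth} contains the smoothing and the proofs of the results stated above.

\section{Notation and preliminary facts}\label{s:prel}

The letters $C,c$ denote positive absolute constants, which may change from line to line. We write $B(x,t)$ for open discs, $\DD=B(0,1)$, and $\HH$ for length. The norm of a matrix is the operator norm, so that $|A^{-1}|=|A|/|\det A|$.

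Let $u$ be as in Theorem~\ref{pointwise}. Then $u$ and $f$ are differentiable a.e.~\cite{GL}, and at almost every point the differential of each of them is either invertible or zero (\cite{HMPS}, see also~\cite[Section~3]{P}). Moreover, $u$ has an invertible differential at $x$ if and only if $f$ has one at $u(x)$. The area formula on the set $\Omega_0$ of these points gives
\begin{equation}\label{area}
\int_\Delta|Df|^q=\int_{\Omega_0}|(Du)^{-1}|^q\,|\det Du|\,,\qquad\text{in particular}\qquad\int_\Delta|Df|=\int_\Omega|Du|\,.
\end{equation}
We will also use, for both $u$ and $f$, the classical oscillation estimate
\begin{equation}\label{osc}
\diam u\big(\overline B(x,t)\big)\le 4\pi t\avg_{B(x,2t)}|Du|\qquad\text{if }B(x,2t)\subseteq\Omega\,.
\end{equation}
Indeed, since $u$ is open, $\diam u(\overline B(x,s))=\diam u(\partial B(x,s))\le\int_{\partial B(x,s)}|Du|$ for a.e. $s\in(t,2t)$, and it suffices to integrate in $s$.

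\begin{lemma}\label{degree}
Let $w:U\to U'$ be a homeomorphism between bounded open sets, and let $v:U\to\R^2$ be continuous and locally injective, with $|v-w|\le\frac12 d(w,\partial U')$. Then $v$ is a homeomorphism of $U$ onto $U'$, with the same orientation as $w$ on each component.
\end{lemma}
\begin{proof}
We may assume that $U$ is connected. The maps $w_t=(1-t)w+tv$ take values in $U'$ and satisfy $d(w_t,\partial U')\le\frac32d(w,\partial U')$, so they form a proper homotopy. Hence $v$ has the same degree $\pm1$ as $w$. Since $v$ is a local homeomorphism, its local degree is constant, and so every point of $U'$ has exactly one preimage.
\end{proof}

\begin{definition}[Controlled and piecewise $C^1$ maps]
Let $w:U\to U'$ be a homeomorphism, and let $g$, $g^*$ be positive continuous functions on $U$, $U'$. We call $w$ \emph{$(g,g^*)$-controlled} if $w$ and $w^{-1}$ are locally Lipschitz, $|Dw|\le g$ a.e. and $|Dw^{-1}|\le g^*$ a.e. We call $w$ \emph{piecewise $C^1$} at $x$ if a line or a circle through $x$ divides a small disc around $x$ into two open parts, on each of which $Dw$ is uniformly continuous.
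\end{definition}

\begin{definition}[Gauge and tiling]
Let $\kappa=10^{-3}$. A \emph{gauge} on a bounded open set $U$ is a $\kappa$-Lipschitz function $\delta:\R^2\to[0,\infty)$ with $\{\delta>0\}=U$. Its \emph{tiling} $\T(\delta)$ consists of the maximal closed dyadic squares $Q$ whose side satisfies $\ell(Q)\le\min_Q\delta$. We denote by $\Q(\delta)$ the union of their boundaries, regarded as a graph whose vertices are the corners of the squares.
\end{definition}

Every function on $U$ which is locally bounded below by positive constants dominates a gauge: extend it by $0$ and take its largest $\kappa$-Lipschitz minorant. The tiling covers $U$ and is locally finite in $U$. By maximality,
\begin{equation}\label{side}
\ell(Q)\le\delta\le3\ell(Q)\qquad\text{on every }Q\in\T(\delta)\,.
\end{equation}
Thus the sides of two touching squares have ratio at most $2$. Every edge of $\Q(\delta)$ is a whole side of some square, and every vertex has degree $3$ or $4$.

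\begin{definition}[Cells, grid and interpolation]
Around each vertex $a$ of degree $4$ of $\Q(\delta)$, take the rhombus with corners $a\pm(\ell_a/4,0)$, $a\pm(0,\ell_a/4)$, where $\ell_a$ is the least side of the four squares at $a$. The \emph{cells} of $\delta$ are these closed rhombi and the closures of what is left of the squares. The \emph{grid} $G$ is the union of the boundaries of the cells. Joining the center of each cell (that is, of the rhombus or of the original square) to the vertices of $G$ on its boundary, we get a triangulation of $U$. The \emph{interpolation} $\bar w$ of a map $w$ is affine on each triangle and equals $w$ at its vertices.
\end{definition}

The cells are convex, and a cell containing $x$ has diameter at most $\sqrt2\,\delta(x)$. Every vertex of $G$ has degree $3$, with angles between $\pi/2$ and $\pi$. In $B(x,100\delta(x))$ all the vertices of the triangulation belong to a lattice $s\mathbb Z^2$ with $s\ge c\delta(x)$, so only finitely many configurations occur there, up to similarities. In particular, edges have length at least $c\delta$, disjoint edges have distance at least $c\delta$, and each triangle contains a disc of radius $c\delta$. Hence, for an affine map $A$ and a triangle $T$,
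\begin{equation}\label{interp}
|w-A|\le t\ \text{ on }T\quad\Longrightarrow\quad|\bar w-A|\le t\,,\quad|D\bar w-DA|\le Ct/\delta\ \text{ on }T\,.
\end{equation}

\section{Extension from the circle}\label{s:ext}

This section is devoted to the following result. For constant $\rho$, the estimates are Kovalev's theorem~\cite{K2}. The proof follows his method~\cite{K1,K2}, which combines a conformal map, the Beurling--Ahlfors extension~\cite{BA} and bounds for the harmonic measure. We give it in full, since we need a variable $\rho$ and some regularity.

\begin{proposition}\label{ext}
Let $\varphi:\partial\DD\to\R^2$, and let $\rho:\R^2\to[0,\infty)$ be $1$-Lipschitz and positive on $\varphi(\partial\DD)$. Assume that
\begin{equation}\label{exthyp}
\rho(\varphi(\xi))\,|\xi-\xi'|\le|\varphi(\xi)-\varphi(\xi')|\le\Lambda|\xi-\xi'|\qquad\forall\,\xi,\xi'\in\partial\DD\,,
\end{equation}
and let $V$ be the bounded domain enclosed by $\varphi(\partial\DD)$. Then $\varphi$ extends to a homeomorphism $E:\overline\DD\to\overline V$, which is a $C^1$ diffeomorphism of $\DD$ onto $V$ with
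\[
|DE|\le C\Lambda\ \text{ in }\DD\,,\qquad\rho\,|DE^{-1}|\le C\ \text{ in }V\,.
\]
Moreover, $DE$ extends continuously to every open arc of $\partial\DD$ on which $\varphi$ is smooth.
\end{proposition}

We recall what we need about a conformal map $\Phi$ of $\DD$ onto a Jordan domain $V$ (see~\cite{GM,Pom}). It extends to a homeomorphism of the closures, and it is smooth, with $\Phi'\ne0$, up to every open arc whose image is a smooth regular curve. Let $y=\Phi(z)$ and $d=d(y,\partial V)$. Koebe's theorem gives
\begin{equation}\label{koebe}
d\le(1-|z|^2)|\Phi'(z)|\le4d\,.
\end{equation}
By Beurling's projection theorem, the harmonic measure at $y$ of a closed set $X\subseteq\partial V$ is at most $C\sqrt{d/d(y,X)}$, and at most $C\sqrt{\diam X/d}$. Therefore, if a closed arc $J\subseteq\partial\DD$ has harmonic measure at least $1/40$ at $z$, then
\begin{equation}\label{beurling}
d\big(y,\Phi(J)\big)\le Cd\,,\qquad\diam\Phi(J)\ge cd\,.
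\end{equation}
Write $z=e^{i(t+is)}$ with $s>0$. By the Poisson formula, \eqref{beurling} applies to $J=e^{iI}$ for every interval $I\subseteq[t-2s,t+2s]$ of length at least $s/2$. If $s\ge1/2$, it also applies to every arc of length $2\pi/3$.

\begin{proof}[Proof of Proposition~\ref{ext}]
Up to a reflection, $\varphi$ is positively oriented. Choose $\Phi$ so that $\psi=\varphi^{-1}\circ\Phi$ fixes the cube roots of unity. Then $\psi(e^{it})=e^{ih(t)}$, where $h$ is an increasing homeomorphism of $\R$ which fixes the multiples of $2\pi/3$. The function $h(t)-t$ is $2\pi$-periodic and bounded by $2\pi/3$.

\step{I}{Definition of $E$.}
For $\zeta=t+is$ with $s\ge0$, set
\[
\alpha=\int_0^1h(t+\tau s)\,d\tau\,,\qquad\beta=\int_0^1h(t-\tau s)\,d\tau\,,\qquad H(\zeta)=\frac{\alpha+\beta}2+i(\alpha-\beta)\,.
\]
For $s>0$ these functions are $C^1$, and
\[
s\,\frac{\partial(\alpha,\beta)}{\partial(t,s)}=\begin{pmatrix}\mu_+&\nu_+\\ \mu_-&-\nu_-\end{pmatrix},
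\]
where $\mu_\pm=|h(t\pm s)-h(t)|$, $\nu_+=h(t+s)-\alpha$ and $\nu_-=\beta-h(t-s)$. By monotonicity,
\begin{equation}\label{nu}
\tfrac12|h(t\pm s)-h(t\pm s/2)|\le\nu_\pm\le\mu_\pm\,.
\end{equation}
Since $s^2\det DH=\mu_+\nu_-+\mu_-\nu_+\ge(\mu_++\mu_-)\min\nu_\pm>0$, we obtain
\begin{equation}\label{DH}
|DH|\le C\,\frac{h(t+s)-h(t-s)}s\,,\qquad|(DH)^{-1}|\le\frac{Cs}{\min\nu_\pm}\,.
\end{equation}
The bound on $h(t)-t$ also gives $|H-\zeta|\le C$ and $|DH-\mathrm{Id}|\le C/s$. Let $\chi$ be a smooth cutoff function, equal to $1$ for $s\le s_0$ and to $0$ for $s\ge2s_0$, with $|\chi'|\le2/s_0$. Put $\widetilde H=\zeta+\chi(s)(H-\zeta)$. For a large absolute constant $s_0$, we have $|D\widetilde H-\mathrm{Id}|\le1/2$ when $s\ge s_0$.

The formula $\Psi(e^{i\zeta})=e^{i\widetilde H(\zeta)}$ defines a continuous map of $\overline\DD$, equal to $\psi$ on $\partial\DD$ and to the identity near $0$. It is a proper local diffeomorphism of $\DD$ into itself, hence a $C^1$ diffeomorphism. Since $|\widetilde H-\zeta|\le C$, the singular values of $D\Psi(e^{i\zeta})$ are comparable to those of $D\widetilde H(\zeta)$. We set $E=\Phi\circ\Psi^{-1}$, which extends $\varphi$.

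On an interval corresponding to an arc where $\varphi$ is smooth, $h$ is smooth and $h'>0$. There $H$ is smooth up to $s=0$, with $DH=h'\,\mathrm{Id}$ at $s=0$. This proves the last assertion.

Fix now $z=e^{i(t+is)}$, $y=\Phi(z)$ and $d=d(y,\partial V)$. By~\eqref{koebe}, $|\Phi'(z)|$ is comparable to $d/\min\{s,1\}$.

\step{II}{Estimate on $DE$.}
For any interval $I$, the set $\Phi(e^{iI})=\varphi(e^{ih(I)})$ has diameter at most $\Lambda|h(I)|$. Hence~\eqref{beurling} and~\eqref{nu} give $\nu_\pm\ge cd/\Lambda$. For $s\le s_0$, \eqref{DH} then yields
$|(D\Psi(z))^{-1}|\le C\Lambda\min\{s,1\}/d$. The same is true for $s\ge s_0$, because $d\le2\Lambda$. Thus $|DE|\le C\Lambda$.

\step{III}{Estimate on $DE^{-1}$.}
Put $\mu=h(t+s)-h(t-s)$ if $s\le1/2$, and $\mu=1$ otherwise. Then $\mu\le C$, and Step~I gives $|DE^{-1}(y)|\le C\mu/d$. We claim that there are $\xi,\xi'\in\partial\DD$ with
\begin{equation}\label{twopoints}
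|\xi-\xi'|\ge c\mu\,,\qquad|\varphi(\xi)-y|+|\varphi(\xi')-y|\le Cd\,.
\end{equation}
If $s\le1/2$, by~\eqref{beurling} we find $t_-\in[t-2s,t-s]$ and $t_+\in[t+s,t+2s]$ with $|\Phi(e^{it_\pm})-y|\le Cd$. Since $t_+-t_-<2\pi/3$, we have $\mu\le h(t_+)-h(t_-)\le4\pi/3$, so the points $e^{ih(t_\pm)}$ satisfy~\eqref{twopoints}. If $s>1/2$, each of the three closed arcs between the cube roots of unity contains a point whose image under $\Phi$ is within $Cd$ of $y$. These arcs are preserved by $\psi$ and have no common point, so two of the three images under $\psi$ are at distance at least $c$. The claim follows.

By~\eqref{exthyp} and~\eqref{twopoints}, $\rho(y)\le\rho(\varphi(\xi))+Cd\le Cd/\mu$. Hence $\rho(y)|DE^{-1}(y)|\le C$.
\end{proof}

\section{Approximation on the grid}\label{s:grid}

In this section and in the next one, $u$ is as in Theorem~\ref{pointwise} and $0<\eps\le1$ is fixed. We choose a gauge $\delta$ on $\Omega$ so small that
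\begin{equation}\label{gauge}
100\,\delta(x)\le\eps\, d_\Omega(x)\,,\qquad100\diam u\big(B(x,20\delta(x))\big)\le\eps\, d_\Delta(u(x))\qquad\forall\,x\in\Omega\,.
\end{equation}
Cells, grid and interpolation refer to this gauge. We use three small absolute constants $\sigma,\theta,\eta$, which are fixed in this order in Section~\ref{ss:const}.

\begin{definition}[Good vertices]
A vertex $a$ of $G$ is \emph{good} if there is an invertible affine map $A$ such that $|u-A|\le\eta\, m\,\delta(a)$ on $B(a,10\delta(a))$, where $m=|(DA)^{-1}|^{-1}$. Otherwise it is \emph{bad}.
\end{definition}

\begin{definition}[The gauge in the target]
For $y\in\Delta$, let $R(y)$ be the supremum of the radii of the closed discs $B\subseteq\Delta$ centered at $y$ such that $\diam f(B)\le\theta\min_B\delta\circ f$. Put $R=0$ outside $\Delta$, and $r=\kappa R$.
\end{definition}

The condition on $B$ is inherited by the discs contained in $B$. Therefore $R$ is $1$-Lipschitz, and $r$ is a gauge on $\Delta$. By definition,
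\begin{equation}\label{R}
|f(y')-f(y'')|\le\theta\,\delta(f(y'))\qquad\forall\,y',y''\in B(y,R(y))\,.
\end{equation}
The derivatives will be bounded by the two positive continuous functions
\[
g(x)=\avg_{B(x,40\delta(x))}|Du|\,,\qquad g^*(y)=\frac{\delta(f(y))}{r(y)}\,.
\]
The goal of the section is the following.

\begin{proposition}\label{grid}
There is a continuous injective map $\varphi:G\to\Delta$, finitely piecewise affine on each edge and equal to $\bar u$ on the edges with two good endpoints, such that for every cell $F$, every $x_0\in F$ and all $x,x'\in\partial F$,
\begin{gather}
f(\varphi(x))\in B(x_0,3\delta(x_0))\,,\label{near}\\
\frac{|x-x'|}{Cg^*(\varphi(x))}\le|\varphi(x)-\varphi(x')|\le Cg(x_0)\,|x-x'|\,.\label{twosided}
\end{gather}
\end{proposition}

\subsection{Choice of the constants and first estimates}\label{ss:const}

Fix $\sigma\le1/100$ so that the discs $B(a,10\sigma\delta(a))$ around the vertices of $G$ are pairwise disjoint, and each of them meets only the three edges at its center. For a bad vertex $a$, put $B_a=\overline B(a,3\sigma\delta(a))$. For an edge $e$, let $e^*$ be the segment obtained from $e$ by removing $B(a,\sigma\delta(a))$ for each bad endpoint $a$. We call the sets $B_a$ and $e^*$ \emph{pieces}. Two different pieces are \emph{linked} if they are $B_a$ and $e^*$ with $a$ an endpoint of $e$, or if they come from two edges with a common good endpoint.

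Whichever vertices are good, different pieces which are not linked have distance at least $c\sigma\delta$. So, writing $N_j(X)=\{x\in\Omega:d(x,X)\le j\theta\delta(x)\}$, we can fix $\theta\le\sigma/100$ in such a way that
\begin{equation}\label{sep}
N_{10}(X)\cap N_{10}(X')=\emptyset\qquad\text{if the pieces $X\ne X'$ are not linked.}
\end{equation}
Notice that $N_{10}(B_a)\subseteq B(a,4\sigma\delta(a))$. Finally, we fix $\eta\le\theta/4$ so small that, by~\eqref{interp}, $|D\bar u-DA|\le m/2$ on $B(a,5\delta(a))$ for every good vertex $a$.

\begin{lemma}\label{maximal}
One has $g\le M_\eps Du$ in $\Omega$ and $g^*\le CM_\eps Df$ in $\Delta$.
\end{lemma}
\begin{proof}
The first inequality follows from~\eqref{gauge}. Let $y=u(x)$. By~\eqref{R}, $B(y,R(y))\subseteq u(B(x,\delta(x)))$, so $100R(y)\le\eps\, d_\Delta(y)$. The disc $B=\overline B(y,2R(y))$ is then contained in $\Delta$, and by the definition of $R$
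\[
\diam f(B)>\theta\min_B\delta\circ f\ge\theta\big(\delta(x)-\kappa\diam f(B)\big)\,.
\]
Hence, by~\eqref{osc}, $\theta\delta(x)/2\le\diam f(B)\le CR(y)\avg_{B(y,4R(y))}|Df|$.
\end{proof}

\begin{lemma}\label{good}
Let $a$ be a good vertex and $x,x'\in B(a,5\delta(a))$. Then $\bar u(x)\in\Delta$, and
\[
|f(\bar u(x))-x|\le\theta\delta(x)\,,\qquad|x-x'|\le Cg^*(\bar u(x))\,|\bar u(x)-\bar u(x')|\,.
\]
\end{lemma}
\begin{proof}
Put $y=\bar u(x)$. By~\eqref{interp}, $|y-A(x)|\le\eta m\delta(a)$. Thus the map $\xi\mapsto\xi+(DA)^{-1}(y-u(\xi))$ sends $\overline B(x,2\eta\delta(a))$ into itself. A fixed point satisfies $u(\xi)=y$, which proves the first two claims.

By~\eqref{R} and the definition of good vertex, $B(y,R(y))$ is contained in the ellipse $A\big(B(f(y),2\theta\delta(a))\big)$, whose minor semiaxis is $2\theta m\delta(a)$. Hence $1/m\le Cg^*(y)$. On the other hand, $|\bar u(x)-\bar u(x')|\ge m|x-x'|/2$ by the choice of $\eta$.
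\end{proof}

\subsection{Regular trees}

\begin{definition}[Regular tree]
A finite polygonal tree $T\subseteq\Delta$ is \emph{$K$-regular} if, whenever $y,y'\in T$ and $|y-y'|\le r(y)/K$, the arc of $T$ between $y$ and $y'$ has length at most $K|y-y'|$.
\end{definition}

This property passes to closed connected subsets. Segments are $10$-regular, and so are the trees made of edges of $\Q(r)$. Indeed, let $y,y'$ be points of such a tree with $|y-y'|\le r(y)/10$. By~\eqref{side}, two edges containing them have their endpoints in a lattice $s\mathbb Z^2$ with $s\ge r(y)/4$. Being parallel to the axes, these edges must coincide or meet at a vertex, with an angle of at least $\pi/2$.

\begin{lemma}\label{attach}
Let $H$ and $P$ be $10$-regular trees. Assume that $d(y,H)\ge r(y)$ for all $y\in P$, with equality at $y_0\in P$, and let $y_1$ be a point of $H$ nearest to $y_0$. Then the segment $S=[y_0,y_1]$ meets $P$ only at $y_0$ and $H$ only at $y_1$, and $H\cup S\cup P$ is a $100$-regular tree.
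\end{lemma}
\begin{proof}
Let $z\in S$, so that $d(z,H)=|z-y_1|=r(y_0)-|z-y_0|$. For $y\in H$ we get
\[
|z-y_1|\le|y-z|\,,\qquad|y-y_1|\le2|y-z|\,.
\]
For $y\in P$ we have
\[
|y-z|\ge d(y,H)-d(z,H)\ge r(y)-r(y_0)+|z-y_0|\ge(1-\kappa)|z-y_0|-\kappa|y-z|\,,
\]
and so $|z-y_0|\le2|y-z|$ and $|y-y_0|\le3|y-z|$. This gives the claim about the intersections. By the regularity of $H$ and $P$, it also shows that the arc from $y\in H\cup P$ to $z$ has length at most $32|y-z|$ whenever $|y-z|\le\max\{r(y),r(z)\}/100$. Finally, if $y\in P$ and $y'\in H$, then $|y-y'|\ge\max\{r(y),r(y')\}/2$, and there is nothing to check.
\end{proof}

For a curve $K\subseteq\Delta$, let $[K]$ be the union of the boundaries of the squares of $\T(r)$ which meet $K$. It is a finite connected subgraph of $\Q(r)$, and each of its points lies in $B(y,R(y))$ for some $y\in K$. Moreover,
\begin{equation}\label{length}
\HH([K])\le C\,\HH(K)\qquad\text{if }\ \diam f(K)>\theta\max_K\delta\circ f\,.
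\end{equation}
In fact, let $Q\in\T(r)$ contain a point $y\in K$. By~\eqref{R} the curve leaves $B(y,R(y))$, so its part in the concentric square $3Q$ has length at least $\ell(Q)$. The squares $3Q$ have bounded overlap by~\eqref{side}, and~\eqref{length} follows.

\subsection{Construction of $\varphi$}

\begin{proof}[Proof of Proposition~\ref{grid}]
The map is defined in the first three steps and estimated in the last two.

\step{I}{A tree for each bad vertex and an arc for each edge.}
Let $a$ be a bad vertex. By Fubini's theorem there is a circle $Z_a$ centered at $a$, with radius between $2\sigma\delta(a)$ and $3\sigma\delta(a)$, such that
\begin{equation}\label{fub1}
\HH(u(Z_a))\le\frac C{\delta(a)}\int_{B(a,3\delta(a))}|Du|\,.
\end{equation}
Let $H_a$ be a spanning tree of the graph $[u(Z_a)]$, and put $U_a=\{y\in\Delta:d(y,H_a)\le r(y)\}$. Since $H_a$ contains all the corners of the squares meeting $u(Z_a)$, we have $u(Z_a)\subseteq U_a$.

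Let $e$ be an edge with two bad endpoints $a,b$. Again by Fubini's theorem, we can translate $e^*$ orthogonally, by at most $\theta\delta(a)$, to a segment $\tilde e$ with
\begin{equation}\label{fub2}
\HH(u(\tilde e))\le\frac C{\delta(a)}\int_{B(a,3\delta(a))}|Du|\,.
\end{equation}
This segment crosses $Z_a$ and $Z_b$, so $[u(\tilde e)]$ contains a vertex of $H_a$ and a vertex of $H_b$. Let $P_e$ be a simple path joining them in $[u(\tilde e)]$.

If $e$ has a good endpoint, let $P_e$ be the segment $\bar u(e^*)$. If the other endpoint $b$ is bad, then $f(P_e)$ crosses $Z_b$ by Lemma~\ref{good}.

In all cases, $H_a$ and $P_e$ are $10$-regular, and $P_e$ meets $U_a$ for each bad endpoint $a$ of $e$. By~\eqref{R} and Lemma~\ref{good},
\[
f(H_a)\subseteq N_1(B_a)\,,\qquad f(U_a)\subseteq N_3(B_a)\,,\qquad f(P_e)\subseteq N_3(e^*)\,.
\]
In particular, the sets $U_a$ are pairwise disjoint.

\step{II}{Joining the arcs to the trees.}
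We select a subarc $P'_e$ of $P_e$, where $e$ has endpoints $a$ and $b$. If both are good, $P'_e=P_e$. If both are bad, $P_e'$ goes from $U_a$ to $U_b$ and meets these sets only at its ends. If $a$ is good and $b$ is bad, $P'_e$ goes from $u(a)$ to the first point of $U_b$. In this last case $P'_e$ contains at least half of $\bar u(e)$, by Lemma~\ref{good} and because $f(U_b)\subseteq B(b,4\sigma\delta(b))$.

For each bad endpoint $a$ of $e$, join the end of $P_e'$ in $U_a$ to a nearest point $y_{e,a}$ of $H_a$ by a segment $S_{e,a}$. By Lemma~\ref{attach},
\begin{equation}\label{regular}
H_a\cup S_{e,a}\cup P'_e\quad\text{is a $100$-regular tree.}
\end{equation}
Let $\Gamma_e$ be the union of $P'_e$ and of these segments, of which there are at most two. By~\eqref{R},
\begin{equation}\label{where}
f(\Gamma_e)\subseteq N_5(e^*)\,,\qquad f(H_a\cup S_{e,a})\subseteq N_5(B_a)\,.
\end{equation}
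From~\eqref{sep}, \eqref{where} and Lemma~\ref{attach} we see that $\Gamma_e$ is an arc, that it meets $H_a$ only if $a$ is an endpoint of $e$, and then only at $y_{e,a}$.

We also record the following fact. Let $y\in\Gamma_e$ and $y'\in\Gamma_{e'}$, with $e\ne e'$ and $|y-y'|\le r(y)$. Then
\begin{equation}\label{twoarcs}
\text{$e$ and $e'$ have a common good endpoint,}\qquad y\in P'_e\,,\qquad y'\in P'_{e'}\,.
\end{equation}
Indeed, by~\eqref{R} and~\eqref{where}, both $f(y)$ and $f(y')$ belong to $N_{10}(e^*)\cap N_{10}(e'^*)$, so the two pieces are linked. If $y$ or $y'$ were on a segment $S_{e,b}$ or $S_{e',b}$, then $B_b$ would be linked to both pieces. The bad vertex $b$ would be a second common endpoint of $e$ and $e'$, which is impossible.

By~\eqref{twoarcs} and Lemma~\ref{good}, two arcs $\Gamma_e$ and $\Gamma_{e'}$ can meet only at the point $u(a)$, where $a$ is a common good endpoint.

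\step{III}{Definition of $\varphi$.}
For a good vertex $a$, put $\varphi(a)=u(a)$. For a bad vertex $a$, the three points $y_{e,a}$ are distinct. The smallest connected subset $Y_a$ of $H_a$ containing them consists of three arcs, which join these points to a common point and are otherwise disjoint; one of the arcs may reduce to a point. We call $\varphi(a)$ the common point. This is where we use that the vertices of $G$ have degree $3$.

For an edge $e$ with endpoints $a,b$, we prolong $\Gamma_e$ by the corresponding arcs of $Y_a$ and $Y_b$, when these are defined. We obtain a polygonal arc $\gamma_e$ from $\varphi(a)$ to $\varphi(b)$, and we let $\varphi$ map $e$ onto $\gamma_e$ with constant speed $s_e$. By Step~II, $\varphi$ is injective. It equals $\bar u$ on the edges with two good endpoints, and~\eqref{near} follows from~\eqref{where}.

\step{IV}{Bounds on the speed.}
Let $e$ be an edge of a cell $F$, and let $x_0\in F$. By~\eqref{length}, \eqref{fub1} and~\eqref{fub2}, the parts of $\gamma_e$ which were taken from $\Q(r)$ have length at most $C\delta(x_0)g(x_0)$. The rest of $\gamma_e$ consists of at most three segments, which satisfy the same bound by~\eqref{near} and~\eqref{osc}. Hence $s_e\le Cg(x_0)$. Since arcs and chords of $\partial F$ are comparable, the upper bound in~\eqref{twosided} follows.

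The images under $f$ of the two ends of $\gamma_e$ lie in $B(a,4\sigma\delta(a))$ and in $B(b,4\sigma\delta(b))$, so their distance is at least $6\sigma\delta(a)$. By~\eqref{R}, $\gamma_e$ is not contained in any disc $B(y,R(y))$. Thus $\HH(\gamma_e)\ge R(y)$ for every $y\in\gamma_e$, and
\begin{equation}\label{speed}
s_e\ge c/g^*(y)\qquad\forall\,y\in\gamma_e\,.
\end{equation}

\step{V}{The lower bound in~\eqref{twosided}.}
Let $x,x'\in\partial F$, $y=\varphi(x)$ and $y'=\varphi(x')$. We have to show that
\begin{equation}\label{goal}
|x-x'|\le Cg^*(y)\,|y-y'|\,.
\end{equation}
This is clear if $|y-y'|>r(y)/100$, because $|x-x'|\le2\delta(f(y))$. Assume then that $|y-y'|\le r(y)/100$.

Suppose first that $y\in\Gamma_e$ and $y'\in\Gamma_{e'}$ with $e\neq e'$. By~\eqref{twoarcs}, the two edges have a common good endpoint $a$, and $y=\bar u(\xi)$, $y'=\bar u(\xi')$ for some $\xi\in e$, $\xi'\in e'$. Since $\HH(\gamma_e)\ge\frac12\HH(\bar u(e))$, we have $|x-a|\le2|\xi-a|$, and in the same way $|x'-a|\le2|\xi'-a|$. The angle between $e$ and $e'$ is at least $\pi/2$, so $|x-x'|\le C|\xi-\xi'|$. Now~\eqref{goal} follows from Lemma~\ref{good}.

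In the remaining cases, \eqref{R}, \eqref{sep} and~\eqref{where} show that $y$ and $y'$ lie in one tree $Y_a\cup S_{e,a}\cup P'_e$, or on one segment $\bar u(e)$ where $e$ has two good endpoints. By~\eqref{regular}, they are joined in $\varphi(G)$ by an arc of length at most $100|y-y'|\le r(y)$. On this arc $g^*\le2g^*(y)$. By~\eqref{speed}, its preimage under $\varphi$ is a path from $x$ to $x'$ of length at most $Cg^*(y)|y-y'|$, and~\eqref{goal} is proved.
\end{proof}

\section{Approximation inside the cells}\label{s:cells}

We keep the notation of Section~\ref{s:grid}, and we call a cell \emph{good} if all the vertices of $G$ on its boundary are good.

\begin{proposition}\label{cells}
There is a $(Cg,Cg^*)$-controlled homeomorphism $w:\Omega\to\Delta$ which is piecewise $C^1$ outside a locally finite subset of $\Omega$, equals $\bar u$ on the good cells, and satisfies
\begin{equation}\label{wnear}
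|f(w(x))-x|<3\delta(x)\qquad\forall\,x\in\Omega\,.
\end{equation}
\end{proposition}

\begin{proof}
For a cell $F$, let $V_F$ be the bounded domain enclosed by $\varphi(\partial F)$. By~\eqref{near}, and since the image of a disc is simply connected,
\begin{equation}\label{VF}
\overline{V_F}\subseteq u\big(B(x,3\delta(x))\big)\qquad\forall\,x\in F\,.
\end{equation}

\step{I}{Extension to each cell.}
On a good cell we put $w=\bar u$. By Lemma~\ref{good}, this is an injective extension of $\varphi$, so it maps $F$ onto $\overline{V_F}$, and $|Dw^{-1}|\le Cg^*$. The bound $|Dw|\le Cg$ follows from~\eqref{osc} and from~\eqref{interp} with $A$ constant.

Let $F$ be any other cell, with center $x_F$. Define $\pi:F\to\overline\DD$ by
\[
\pi\big(x_F+t(x-x_F)\big)=t\,\frac{x-x_F}{|x-x_F|}\qquad x\in\partial F\,,\ 0\le t\le1\,.
\]
The map $\delta(x_F)\pi$ is $C$ bi-Lipschitz, and it is smooth on each closed triangle of $F$, except at $x_F$. By~\eqref{VF}, $\delta\circ f$ is comparable to $\delta(x_F)$ on $\overline{V_F}$. Hence~\eqref{twosided} says that $\varphi\circ\pi^{-1}$ satisfies~\eqref{exthyp} with
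\[
\Lambda=C\delta(x_F)\min_Fg\,,\qquad\rho=c\,r\,.
\]
Let $E$ be its extension given by Proposition~\ref{ext}, and put $w=E\circ\pi$ on $F$. Then $|Dw|\le Cg$ in $F$, and $|Dw^{-1}|\le C\delta(x_F)/r\le Cg^*$ in $V_F$.

The map $w$ is continuous in $\Omega$ and satisfies~\eqref{wnear}, by~\eqref{VF}. By the last assertion of Proposition~\ref{ext}, it is piecewise $C^1$ except possibly at the vertices of the triangulation and at the points of the edges where $\varphi$ is not locally affine.

\step{II}{The map $w$ is a homeomorphism.}
We claim that $V_F\cap\varphi(G)=\emptyset$ for every cell $F$. Let $x\in G\setminus F$. Since $F$ is convex, there is a linear function $\lambda$, constant on no edge, with $\lambda(x)>\max_F\lambda$. The angles at the vertices of $G$ are at most $\pi$, so from every vertex there starts an edge along which $\lambda$ increases. We thus find an infinite path in $G$, starting at $x$, along which $\lambda$ increases. This path avoids $F$ and leaves every compact subset of $\Omega$. Its image under $\varphi$ avoids $\partial V_F$, and by~\eqref{near} it leaves the compact set $\overline{V_F}\subseteq\Delta$. Hence $\varphi(x)\notin V_F$, and the claim follows.

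Each $V_F$ is therefore a connected component of $\R^2\setminus\varphi(G)$. Different cells give components with different boundaries, so these components are disjoint and $w$ is injective. By~\eqref{gauge}, \eqref{wnear} and Lemma~\ref{degree}, $w(\Omega)=\Delta$. Finally, $G$ and $\varphi(G)$ are locally finite unions of segments, so the bounds of Step~I imply that $w$ and $w^{-1}$ are locally Lipschitz.
\end{proof}

\section{Smooth and piecewise affine approximation}\label{s:smooth}

It remains to regularize $w$. The smoothing theorem of~\cite{MP} raises the bi-Lipschitz constant to the power $7/3$, so we use the following statement instead. We say that a homeomorphism $w:U\to U'$ is \emph{approximable} by homeomorphisms of a given class if, for every positive continuous function $\tau$ on $U$, the class contains maps $v_j$ of $U$ onto $U'$ such that $|v_j-w|\le\tau$, and $Dv_j\to Dw$, $Dv_j^{-1}\to Dw^{-1}$ in measure. By a diagonal argument, this notion is transitive.

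\begin{proposition}\label{smooth}
Let $g,g^*$ be any positive continuous functions on $\Omega,\Delta$. Let $w:\Omega\to\Delta$ be a $(g,g^*)$-controlled homeomorphism, piecewise $C^1$ outside a locally finite set $S\subseteq\Omega$. Then $w$ is approximable by $(Cg,Cg^*)$-controlled smooth diffeomorphisms, and also by $(Cg,Cg^*)$-controlled countably piecewise affine homeomorphisms.
\end{proposition}

We first deduce the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{pointwise}]
Let $\delta_k$, $r_k$, $g_k$ and $w_k$ be given by Sections~\ref{s:grid} and~\ref{s:cells} with $\eps=1/k$. By Lemma~\ref{maximal}, the maps $w_k$ satisfy~(ii).

\step{I}{The derivatives of $w_k$ and $w_k^{-1}$ converge almost everywhere.}
Suppose that $u$ has an invertible differential at $x$, and let $A$ be its first order expansion. Then $|u-A|=o(\delta_k(x))$ on $B(x,20\delta_k(x))$. For large $k$, all the cells meeting $B(x,5\delta_k(x))$ are therefore good, and by~\eqref{interp}
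\[
\|Dw_k-Du(x)\|_{L^\infty(B(x,5\delta_k(x)))}\to0\,.
\]
By~\eqref{wnear}, this disc contains $w_k^{-1}(u(x))$. Hence $Dw_k(x)\to Du(x)$ if all the $w_k$ are differentiable at $x$, and $Dw_k^{-1}(u(x))\to Df(u(x))$ if all the $w_k^{-1}$ are differentiable at $u(x)$. This gives the convergence a.e. on the subset of $\Omega$ where $Du$ is invertible, and a.e. on the subset of $\Delta$ where $Df$ is invertible.

Almost every other point $x\in\Omega$ is a Lebesgue point of $Du$ with $Du(x)=0$. There, $|Dw_k(x)|\le CM_{1/k}Du(x)\to0$. The same argument applies to $f$ in $\Delta$.

\step{II}{Definition of $v_k$.}
Apply Proposition~\ref{smooth} to $w_k$, with $\tau=r_k\circ w_k$. We get a map $v_k$, of either type, which satisfies~(ii), and such that $|Dv_k-Dw_k|$ and $|Dv_k^{-1}-Dw_k^{-1}|$ are at most $1/k$ outside sets of measure $2^{-k}$. By Step~I and the Borel--Cantelli lemma, the a.e. convergence in~(iii) holds. By~\eqref{R} and~\eqref{wnear} we have $|f(v_k(x))-x|<4\delta_k(x)$, which together with~\eqref{gauge} gives~(i).

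\step{III}{Convergence in $L^1$.}
Consider the operators which send $h$ to the function $x\mapsto\avg_{B(x,40\delta_k(x))}h$. Since the gauges are $\kappa$-Lipschitz, Fubini's theorem shows that they are uniformly bounded on $L^1(\Omega)$. They converge to the identity on $C_c(\Omega)$, hence $g_k\to|Du|$ in $L^1$. As $|Dv_k|\le Cg_k$, we deduce that $Dv_k\to Du$ in $L^1$. Now, as in~\cite{P}, \eqref{area} gives
\[
\int_\Delta|Dv_k^{-1}|=\int_\Omega|Dv_k|\longrightarrow\int_\Omega|Du|=\int_\Delta|Df|\,.
\]
Together with the a.e. convergence, this implies that $Dv_k^{-1}\to Df$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We take $v=v_k$ for a large $k$. The uniform estimates and the boundary behaviour follow from~(i), because $u(x)$ approaches $\partial\Delta$ if and only if $x$ approaches $\partial\Omega$. For $p=1$, the convergence of $Dv_k$ in $L^p$ is contained in~(iii). For $p>1$, the Hardy--Littlewood theorem gives $M_1Du\in L^p(\Omega)$, so it follows from~(ii) and~(iii) by dominated convergence. The same holds for the inverses, with $q$ in place of $p$.

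If $u$ is $L$-Lipschitz, then $|D(v-u)|\le CL$ by~(ii). Since $v-u$ tends to $0$ at $\partial\Omega$, its extension by $0$ is $CL$-Lipschitz on $\R^2$. Hence $v$ is $CL$-Lipschitz. The argument for $v^{-1}$ is identical.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{energy}]
For $k\ge2$ we have $\det Dv_k>0$ a.e., by~(i) and Lemma~\ref{degree}. Put $W_0(A)=1+|A|^p+|A^{-1}|^q\det A$. By~\eqref{area} and the previous proof, $\int_\Omega W_0(Dv_k)\to\int_\Omega W_0(Du)<\infty$. Since $Dv_k\to Du$ a.e. and $0\le W\le KW_0$, the generalized dominated convergence theorem gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{smooth}]
We remove first the singular lines and then the singular points, in the same order as in the replacement scheme of~\cite{IKO}.

\step{I}{The case $S=\emptyset$.}
Let $x\in\Omega$, and let $A_\pm$ be the two one-sided limits of $Dw$ at $x$. They agree on the tangent to the dividing curve, so $A_+-A_-$ has rank at most one, and the determinant is affine on the segment $K_x=[A_-,A_+]$. Since $w$ is a homeomorphism, $\det A_+$ and $\det A_-$ have the same sign. Therefore the inequalities
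\[
|A|\le g(x)\,,\qquad|A|\le g^*(w(x))\,|\det A|\,,\qquad\det A\ne0\,,
\]
which are valid for $A_\pm$, hold on the whole of $K_x$. The second one means that $|A^{-1}|\le g^*(w(x))$.

We can then choose $t_x>0$ and a disc $B_x$ centered at $x$, of radius less than $d(x,\partial\Omega)/4$, with two properties. First, $d(Dw,K_x)\le t_x$ a.e. on the doubled disc $2B_x$. Second, every matrix $A$ with $d(A,K_x)\le2t_x$ is invertible, and satisfies $|A|\le2g$ and $|A^{-1}|\le2g^*\circ w$ on $B_x$. We extract from these discs a locally finite cover of $\Omega$.

Let $\{\chi_i\}_{i\ge1}$ be a smooth locally finite partition of unity with compact supports. Put $v=\sum_i\chi_iw_i$, where $w_i$ is a mollification of $w$, so that
\[
Dv=\sum_i\chi_i\,Dw_i+\sum_i(w_i-w)\otimes\nabla\chi_i\,.
\]
The support of $\chi_i$ meets finitely many discs $B_x$ of the cover. We take the $i$-th mollification radius smaller than their radii, and so small that $|w_i-w||\nabla\chi_i|\le2^{-i}t_x$ for each of them. By convexity, $d(Dv,K_x)\le2t_x$ on every disc $B_x$ of the cover. Decreasing the radii further, we also get $|v-w|\le\min\{\tau,\frac12d(w,\partial\Delta)\}$ and $g^*\circ w\le2g^*\circ v$. By Lemma~\ref{degree}, $v$ is a diffeomorphism onto $\Delta$, and it is $(2g,4g^*)$-controlled.

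As the radii tend to $0$, $v\to w$ and $v^{-1}\to w^{-1}$ locally uniformly. Moreover, $Dv\to Dw$ locally uniformly on the open set where $w$ is $C^1$, hence $Dv^{-1}\to Dw^{-1}$ on its image. Both sets have full measure, so the step is concluded.

\step{II}{Removal of $S$.}
Apply Step~I to the restriction of $w$ to $\Omega\setminus S$, with $\tau\le d(\cdot,S)$. The resulting map extends to a homeomorphism $w':\Omega\to\Delta$, smooth outside $S$. It is still $(2g,4g^*)$-controlled, because the points of $S$ are isolated.

For each $x_0\in S$, take a disc $B'\subseteq\Delta$ centered at $y_0=w'(x_0)$ on which $g^*$ varies at most by a factor $2$. Then take a closed disc $B\subseteq\Omega$ centered at $x_0$, with $w'(B)\subseteq B'$, on which $g$ varies at most by a factor $2$. We choose the discs $B$ pairwise disjoint and locally finite. By the convexity of $B$ and $B'$,
\[
\frac{|x-x'|}{8g^*(y_0)}\le|w'(x)-w'(x')|\le4g(x_0)\,|x-x'|\qquad\forall\,x,x'\in\partial B\,.
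\]
After a rescaling, Proposition~\ref{ext} applies to the smooth map $w'|_{\partial B}$, with a constant $\rho$. We replace $w'$ in each $B$ by the corresponding extension, which has the same image. The new homeomorphism is $(Cg,Cg^*)$-controlled and piecewise $C^1$ at every point of $\Omega$. The discs and their images can be taken with arbitrarily small diameters and total measure, so $w'$ is approximable by such maps. A second application of Step~I gives the diffeomorphisms.

\step{III}{Piecewise affine maps.}
Let $v$ be one of these diffeomorphisms, put $m(x)=|Dv(x)^{-1}|^{-1}$, and let $t>0$. Choose a gauge $\delta'\le t$ on $\Omega$ such that $|Dv-Dv(x)|\le t\,m(x)$ on $B(x,10\delta'(x))$ for every $x$. By~\eqref{interp}, the corresponding interpolation satisfies
\[
|D\bar v-Dv(x)|\le Ct\,m(x)\qquad\text{a.e. on }B(x,\delta'(x))\,.
\]
For small $t$, the map $\bar v$ is then locally injective, with $|D\bar v|\le2|Dv|$ and $|(D\bar v)^{-1}|\le2|(Dv)^{-1}|$ a.e. Decreasing $\delta'$, we also have $|\bar v-v|\le\min\{\tau,\frac12d(v,\partial\Delta)\}$ and $g^*\circ v\le2g^*\circ\bar v$. By Lemma~\ref{degree}, $\bar v$ is a homeomorphism onto $\Delta$, and it is $(Cg,Cg^*)$-controlled. As $t\to0$, $D\bar v\to Dv$ and $D\bar v^{-1}\to Dv^{-1}$ in $L^\infty_{\rm loc}$, which completes the proof.
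\end{proof}

\end{document}
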